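\documentclass[a4paper,11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm,mathrsfs,enumerate,fullpage}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\scrX}{\mathscr{X}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\eh}{\mathrm{eh}}
\newcommand{\cdh}{\mathrm{cdh}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\rig}{\mathrm{rig}}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\syn}{\mathrm{syn}}
\newcommand{\KGL}{\mathrm{KGL}}
\newcommand{\HZ}{\mathrm{H}\Z}
\newcommand{\SH}{\mathrm{SH}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\ox}{\otimes}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lmm}[thr]{Lemma}
\newtheorem{prp}[thr]{Proposition}
\newtheorem{crl}[thr]{Corollary}
\theoremstyle{definition}\newtheorem{dfn}[thr]{Definition}
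\theoremstyle{remark}\newtheorem{rmk}[thr]{Remark}
\theoremstyle{remark}\newtheorem{prg}[thr]{-}

\title{Cycle complexes and the Flach--Morin triangle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\scrX$ be a regular scheme, proper over $\Z_p$, with arbitrary special fiber. We prove the conjecture ${\bf D}_p(\scrX,n)$ of Flach and Morin for every $p$ and $n$. It says that the $p$-adic \'etale motivic cohomology of $\scrX$, defined with Bloch's cycle complex, is an extension of the $p$-adic $\eh$-cohomology of the special fiber by the de Rham cohomology of the generic fiber modulo the Hodge filtration. We also compute the $\eh$-term from the Frobenius on rigid cohomology. Neither resolution of singularities nor a Gersten conjecture is assumed.
\end{abstract}

\section*{Introduction}
Let $\scrX$ be a regular scheme, proper over $\Z_p$, with generic fiber $X$ and special fiber $Y$, and let $n\ge0$. Bloch's cycle complex $\Z(n)$ gives the $p$-adic \'etale motivic cohomology
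\[
R\Gamma_\et(\scrX,\Q_p(n)):=\big(\lim_r R\Gamma(\scrX_\et,\Z(n)/p^r)\big)[1/p]\ .
\]
The scheme $Y$ is usually singular. For it one uses the analogous complex $R\Gamma_\eh(Y,\Q_p(n))$ in Geisser's $\eh$-topology \cite{Ge06} (see \ref{prg:eh}). Flach and Morin conjectured \cite[Conj.~5.4]{FM} that there is an exact triangle
\begin{equation*}\tag{${\bf D}_p$}
R\Gamma_\dR(X/\Q_p)/F^n[-1]\longrightarrow R\Gamma_\et(\scrX,\Q_p(n))\longrightarrow R\Gamma_\eh(Y,\Q_p(n))\ .
\end{equation*}
They need this triangle at every prime, the bad ones included, to define the correction factor in their conjectural formula for the special values of the zeta function of an arithmetic scheme. They verify it when $\scrX$ is smooth and $n<p-1$. We construct the triangle in general (see Theorem~\ref{thr:main}).

The closest earlier result is the Beilinson fiber square of Antieau, Mathew, Morrow and Nikolaus \cite{AMMN}. It gives a triangle of the same shape in which the last two terms are syntomic cohomology in the sense of \cite{BMS,BL}. Its bearing on zeta values is studied in \cite{FKM}. Our task is therefore to identify the two motivic terms with syntomic ones. Since both are completed before $p$ is inverted, we need comparisons modulo $p^r$ whose error is bounded independently of $r$.

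For the middle term, the comparison is known when $\scrX$ is smooth, by Geisser \cite{Ge04} and Bhatt--Mathew \cite{BM}. In the semistable case it is known for the truncation $\tau^{\le n}$ of the cycle complex \cite{Sa,Zh,BM}. The vanishing of the remaining cohomology sheaves is a statement of Gersten type. For every regular $\scrX$, flat over $\Z_p$, we define a map from the syntomic complex to $\Z(n)/p^r$ and show that the cohomology sheaves of its cone are killed by a fixed integer (see Theorem~\ref{thr:cycle}). We do this by comparing two filtrations on the $K$-theory of a regular local ring. The use of $K$-theory and Adams operations to get results up to bounded torsion goes back to Thomason \cite{Th} and Soul\'e \cite{So}. One of the two filtrations is the left Kan extended one considered in \cite{EM,Bou}.

For the last term, Elmanto and Morrow \cite{EM} prove that rational syntomic cohomology satisfies cdh descent in characteristic $p$. So syntomic and $\eh$-cohomology differ by torsion. This leaves open the possibility of divisible torsion, which would contribute after completion. We show that the torsion has finite exponent (see Theorem~\ref{thr:eh}). The argument combines alterations, flattening and transfers, as in Kelly's work on negative $K$-groups \cite{Ke}.

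The triangle can then be made explicit (see Cor.~\ref{crl:rigid} and Cor.~\ref{crl:explicit}):
\begin{enumerate}[(i)]
\item $R\Gamma_\eh(Y,\Q_p(n))$ is the fiber of $\varphi-p^n$ on the rigid cohomology of $Y$;
\item the groups $H^i_\et(\scrX,\Q_p(n))$ have finite dimension;
\item for $i<2n$ there is an isomorphism $H^{i-1}_\dR(X)/F^n\cong H^i_\et(\scrX,\Q_p(n))$.
\end{enumerate}
Thus, for any regular model, $p$-adic motivic cohomology is glued from the rigid cohomology of one fiber and the de Rham cohomology of the other. The same is true by definition of Besser's syntomic cohomology of a smooth model \cite{Bes}.

\paragraph*{Notation}
Complexes and spectra are regarded as objects of stable $\infty$-categories. Limits, colimits and quotients $E/p^r$ are derived, and $H^i=\pi_{-i}$. A spectrum $E$ is $m$-connective if $\pi_iE=0$ for $i<m$. We write $\Z/p^r(n)=\Z(n)/p^r$. The letter $K$ denotes non-connective $K$-theory, $KH$ is homotopy $K$-theory and $K^M$ is Milnor $K$-theory. Schemes of finite type are assumed to be separated.

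\section{Isogenies}

\begin{dfn}
A family of spectra $(E_\alpha)_\alpha$ is \emph{negligible} if for every $m$ there is a non-zero integer that kills $\pi_mE_\alpha$ for all $\alpha$. A family of maps is an \emph{isogeny} if the family of cones is negligible. We use the same words for a single spectrum or a single map.
\end{dfn}

\begin{rmk}\label{rmk:isog}
Negligible families are stable under shifts and extensions. In particular, if $(E_\alpha)_\alpha$ is negligible then so is $(E_\alpha/p^r)_{\alpha,r}$. If a tower $(E_r)_r$ is a negligible family, then $\lim_rE_r$ is negligible by the Milnor sequence. Hence an isogeny between towers of complexes of $\Z/p^r$-modules induces an equivalence on $(\lim_r-)[1/p]$.
\end{rmk}

\begin{lmm}[Separation of weights]\label{lmm:weights}
Fix integers $a,b$ and pairwise distinct elements $\lambda_j\in\Z_{(p)}$, for $j\ge a$. For each index $\alpha$ let $\cdots\to F_\alpha^{a+1}\to F_\alpha^a$ be a filtered $p$-local spectrum with an endomorphism $\psi$. Assume that
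\begin{enumerate}[(i)]
\item $F_\alpha^j$ is $(j-b)$-connective;
\item $(\psi-\lambda_j)^2=0$ on $\pi_*\gr^jF_\alpha$;
\item the family $(F^a_\alpha)_\alpha$ is negligible.
\end{enumerate}
Then the family $(\gr^jF_\alpha)_\alpha$ is negligible for every $j$.
\end{lmm}
\begin{proof}
Consider the spectral sequence
\[
E_1^{j,m}=\pi_m\gr^jF_\alpha\Rightarrow\pi_mF_\alpha^a\ ,\qquad d_s:E_s^{j,m}\to E_s^{j+s,m-1}\ .
\]
By (i) it converges strongly, and $E_1^{j,m}=0$ unless $a\le j\le m+b$. The differentials commute with $\psi$. So the image of $d_s:E_s^{j,m}\to E_s^{j+s,m-1}$ is killed by $(\psi-\lambda_j)^2$ and by $(\psi-\lambda_{j+s})^2$, hence by $(\lambda_j-\lambda_{j+s})^3$.

The group $E_1^{j,m}$ has a finite filtration whose quotients are $E_\infty^{j,m}$ and the images of the differentials that enter or leave the position $(j,m)$. These differentials range over a finite set independent of $\alpha$. The group $E_\infty^{j,m}$ is a subquotient of $\pi_mF^a_\alpha$, so we conclude by (iii).
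\end{proof}

\section{Cycle complexes}
In this section $\scrX$ is regular, flat and of finite type over $\Z_p$, and $u:X\to\scrX$ is the inclusion of the generic fiber. The letter $R$ denotes the strict henselization of $\scrX$ at a geometric point of characteristic $p$. We write $F$ for its fraction field and $U=\Spec R[1/p]$. The symbol $\eta$ runs over the generic points of $\Spec R/p$.

\begin{prg}[Bloch's complex]
For an equidimensional scheme $S$ of finite type over $\Z_p$ put $\Z(n)(S)=z^n(S,2n-\bullet)$. This complex vanishes in degrees $>2n$ and is contravariant for flat maps. We extend it to limits of \'etale $S$-schemes by taking colimits, and we denote its cohomology by $H^i(S,\Z(n))$. We use the following facts.
\begin{enumerate}
\item[(C1)] If $Z\subset S$ is closed of pure codimension $c$, there is an exact triangle
\[
\Z(n-c)(Z)[-2c]\to\Z(n)(S)\to\Z(n)(S\setminus Z)
\]
(\cite{Le}, \cite[\S3]{Ge04}). For a field $k$ one has $H^n(k,\Z(n))=K_n^M(k)$. For a discrete valuation ring, the boundary map in this degree is the tame symbol up to sign.
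\item[(C2)] If $k$ is a field of characteristic $p$, then $H^i(k,\Z/p^r(n))=0$ for $i\ne n$ \cite{GL00}.
\item[(C3)] On smooth $\Q_p$-schemes the \'etale sheafification of $\Z/p^r(n)$ is $\mu_{p^r}^{\ox n}$. The resulting map $H^i(S,\Z/p^r(n))\to H^i_\et(S,\mu_{p^r}^{\ox n})$ is bijective for $i\le n$ \cite{GL01,Vo}.
\item[(C4)] If $Q$ is a local ring of a smooth $\Z_p$-scheme, or a strict henselization of such a ring, then $H^i(Q,\Z(n))=0$ for $i>n$ \cite[Cor.~4.4]{Ge04}.
\end{enumerate}
We call a class in $H^n_\et(U,\mu_{p^r}^{\ox n})$ \emph{unramified} if its image in $H^n_\et(F,\mu_{p^r}^{\ox n})=K_n^M(F)/p^r$ has zero tame symbol at every $\eta$. Symbols $\{a_1,\dots,a_n\}$ with $a_i\in R^\times$ are unramified.
\end{prg}

\begin{prg}[Syntomic complexes]
Let $\Z_p(n)^\syn$ be the syntomic complex of \cite{BMS}, extended to all schemes in \cite[\S8]{BL}, and let $\Z/p^r(n)^\syn$ be its reduction modulo $p^r$. We write $R\Gamma_\syn(S,\Q_p(n))=\Z_p(n)^\syn(S)[1/p]$. On $\scrX_\et$ there is a comparison map $\Z/p^r(n)^\syn\to Ru_*\mu_{p^r}^{\ox n}$, compatible in $r$.
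\begin{enumerate}
\item[(S1)] The cohomology sheaves of $\Z/p^r(n)^\syn$ lie in degrees $[0,n]$. The comparison map is bijective on $\mathcal H^i$ for $i<n$. It is injective on $\mathcal H^n$, and its image $\mathcal S_r$ there is the subsheaf generated by the symbols of units of $\mathcal O_\scrX$ \cite[Thm.~1.8]{BM}.
\item[(S2)] If $\scrX$ is smooth over $\Z_p$, every unramified class in $H^n_\et(U,\mu_{p^r}^{\ox n})$ is a sum of symbols of units of $R$ (\cite{BK}, \cite[Thm.~3.4.2]{Sa}; see also \cite{BM}).
\end{enumerate}
\end{prg}

\begin{lmm}[Low degrees]\label{lmm:low}
The map $H^i(R,\Z/p^r(n))\to H^i_\et(U,\mu_{p^r}^{\ox n})$ is bijective for $i<n$. For $i=n$ it is injective, and its image is the group of unramified classes. Moreover a class in $H^n(U,\Z/p^r(n))$ extends to $R$ if and only if its restriction to $F$ extends to $R_\eta$ for every $\eta$.
\end{lmm}
\begin{proof}
Let $C=\Z/p^r(n-1)(R/p)[-2]$. By (C1) it is the fiber of the restriction map from $R$ to $U$. Filter $C$ by codimension of support, using (C1) again. A point $y$ of codimension $q$ in $\Spec R/p$ contributes to $H^i(C)$ through the group
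\[
H^{i-2-2q}(k(y),\Z/p^r(n-1-q))\ .
\]
By (C2) this group vanishes unless $i=n+1+q$. Hence $H^i(C)=0$ for $i\le n$, and $H^{n+1}(C)$ injects into $\bigoplus_\eta K^M_{n-1}(k(\eta))/p^r$. The assertions now follow from the localization sequences for $R$ and for the $R_\eta$, together with (C3).
\end{proof}

\begin{prg}[The comparison map]\label{prg:map}
For a subsheaf $\mathcal A\subset R^nu_*\mu_{p^r}^{\ox n}$ put
\[
C(\mathcal A)=\fib\big(\tau^{\le n}Ru_*\mu_{p^r}^{\ox n}\to (R^nu_*\mu_{p^r}^{\ox n}/\mathcal A)[-n]\big)\ .
\]
By (S1) we have $\Z/p^r(n)^\syn\simeq C(\mathcal S_r)$. By (C3) and adjunction there is a map $\Z/p^r(n)\to Ru_*\mu_{p^r}^{\ox n}$ on $\scrX_\et$. Let $\mathcal T_r$ be its image on $\mathcal H^n$. Lemma~\ref{lmm:low} gives $\tau^{\le n}\Z/p^r(n)\simeq C(\mathcal T_r)$ and $\mathcal S_r\subset\mathcal T_r$. We obtain a map of towers
\[
\gamma_r:\Z/p^r(n)^\syn\simeq C(\mathcal S_r)\to C(\mathcal T_r)\simeq\tau^{\le n}\Z/p^r(n)\to\Z/p^r(n)\ ,
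\]
which is an equivalence over $X$. The cohomology sheaves of its cone are $\mathcal T_r/\mathcal S_r$ in degree $n$, and $\mathcal H^i(\Z/p^r(n))$ in the degrees $n<i\le 2n$. The rest of the section bounds their exponents.
\end{prg}

\begin{prg}[The slice filtration]
Let $\SH(\Z_p)$ be the motivic stable category over $\Z_p$, and put $E\langle c\rangle=E(c)[2c]$. For $E\in\SH(\Z_p)$ and a $\Z_p$-scheme $S$, let $E_S$ be the pull-back of $E$ to $\SH(S)$ and let $E(S)$ be its spectrum of global sections. On rings, $E(-)$ commutes with filtered colimits. Let $f_j\KGL$ be the effective covers of the $K$-theory spectrum, and let $s_j\KGL$ be its slices. Bott periodicity gives $(f_j\KGL)\langle c\rangle\simeq f_{j+c}\KGL$. We use the following facts.
\begin{enumerate}
\item[(M1)] One has $\KGL(S)=KH(S)$ \cite{Ci}. For $S$ smooth over $\Z_p$ and $j\le0$ one has $f_j\KGL(S)=K(S)$.
\item[(M2)] The unit map induces an equivalence $s_0(1)\simeq s_0\KGL$, and $s_j\KGL\simeq\HZ\langle j\rangle$ \cite{Ba}. Here $\HZ$ is Spitzweck's ring spectrum \cite{Sp}. It satisfies $\HZ(j)(S)\simeq\Z(j)(S)$ for $S$ smooth over $\Z_p$, and over $\Q_p$ it is the usual motivic cohomology spectrum.
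\item[(M3)] For each $\delta$ there is $b$ such that $f_j\KGL(S)$ is $(j-b)$-connective, for all $j$ and all smooth $S$ of dimension $\le\delta$. This follows from the very effectivity of $f_0\KGL$ \cite{Ba} and the shifted stable connectivity theorem \cite{SS,DHKY}.
\item[(M4)] For $k\ge2$ prime to $p$ there is an Adams operation $\psi^k$ on $\KGL_{(p)}$. It preserves the unit, and it commutes with the Bott map up to the factor $k$ \cite[\S5]{Ri}. By (M2) it acts on $s_j\KGL_{(p)}$ as multiplication by $k^j$.
\item[(M5)] Connective $K$-theory of $\Z_p$-algebras is left Kan extended from smooth $\Z_p$-algebras (Bhatt--Lurie, see \cite[Appendix~A]{EHKSY}).
\end{enumerate}
\end{prg}

Each $E\in\SH(\Z_p)$ can be evaluated on $R$ in two further ways. One uses the smooth algebras that map to $R$, and the other uses a closed embedding into a smooth scheme. The first is the left Kan extension
\[
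LE(R):=\colim_{A\to R}E(A)\qquad (A\text{ smooth over }\Z_p)\ ,
\]
which has a natural map to $E(R)$.

\begin{lmm}\label{lmm:lisse}
\begin{enumerate}[(i)]
\item The spectrum $Lf_j\KGL(R)$ is $j$-connective. For $j\le0$ it maps by an equivalence to $\KGL(R)$.
\item The complex $L\HZ(n)(R)/p^r$ has no cohomology in degrees $>n$. The image of its $H^n$ in $H^n_\et(U,\mu_{p^r}^{\ox n})$ consists of sums of symbols of units of $R$.
\end{enumerate}
\end{lmm}
\begin{proof}
Since $E(-)$ commutes with filtered colimits, we may also allow strict henselizations of smooth algebras in the index category. Consider the full subcategory of local homomorphisms $Q\to R$, where $Q$ is such a strict henselization. Its inclusion has a left adjoint, which sends $A\to R$ to the strict henselization of $A$ at the geometric point given by the residue field of $R$. So this subcategory is cofinal, and $LE(R)=\colim_{Q\to R}E(Q)$.

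By (M2) and (C4) the spectrum $s_j\KGL(Q)$ is $j$-connective. By (M3) the same then holds for $f_j\KGL(Q)$. Colimits preserve connectivity, which gives the first assertions of (i) and (ii). The second assertion of (i) follows from (M1) and (M5), because $R$ is regular.

Finally, the top cohomology group $H^n(L\HZ(n)(R)/p^r)$ is generated by the images of the groups $H^n(Q,\Z/p^r(n))$. By Lemma~\ref{lmm:low} and (S2), an element of such a group gives a sum of symbols of units of $Q$ in $H^n_\et(Q[1/p],\mu_{p^r}^{\ox n})$. Its pull-back to $U$ is a sum of symbols of units of $R$.
\end{proof}

\begin{prg}[Cohomology with supports]\label{prg:supports}
Assume that $i:\scrX\to P$ is a closed immersion into a smooth affine $\Z_p$-scheme, cut out by a regular sequence $t_1,\dots,t_c$. This can be arranged Zariski locally on $\scrX$. Then $i$ is the pull-back of the zero section $0:\Spec\Z_p\to\A^c$ along $t=(t_1,\dots,t_c)$. Homotopy purity gives $0^!E_{\A^c}\langle c\rangle\simeq E$. So the exchange transformation of this cartesian square is a map
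\[
\theta:E_\scrX\longrightarrow i^!E_P\langle c\rangle\ ,
\]
natural in $E\in\SH(\Z_p)$.

For $W$ \'etale over $\scrX$, let $E^!(W)$ be the spectrum of sections over $W$ of the target of $\theta$. We extend $E^!$ by colimits to $R$, $U$, $R_\eta$ and $F$. If $W=\scrX\times_PP'$ with $P'$ \'etale over $P$, then
\begin{equation}\label{eq:supports}
E^!(W)=\fib\big(E\langle c\rangle(P')\to E\langle c\rangle(P'\setminus W)\big)\ .
\end{equation}
Schemes $W$ of this form are cofinal in the colimits just mentioned. We record three properties.
\begin{enumerate}
\item[(P1)] By \eqref{eq:supports}, (M2) and (C1) one has $\HZ(n)^!(W)\simeq\Z(n)(W)$, compatibly with restriction.
\item[(P2)] Over the generic fiber, $\theta$ is an equivalence for every $E$. Indeed $t$ is smooth along $X$, so smooth base change applies.
\item[(P3)] For $E=\KGL$ the map $\theta$ is an equivalence. Indeed it is multiplication by the class of the Koszul complex of $t$, which is the fundamental class of $\scrX$ in $P$. So this is absolute purity for $K$-theory \cite[Thm.~13.6.3]{CD}.
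\end{enumerate}
\end{prg}

\begin{prp}\label{prp:local}
In the situation of \ref{prg:supports}, the maps
\[
L\HZ(n)(R)_{(p)}\to\HZ(n)(R)_{(p)}\xrightarrow{\ \theta\ }\HZ(n)^!(R)_{(p)}
\]
compose to an isogeny, as $R$ ranges over the strict henselizations of $\scrX$ in characteristic $p$.
\end{prp}
\begin{proof}
For $j\ge-c$ let $G_R^j$ be the $p$-localized cone of $Lf_j\KGL(R)\to(f_j\KGL)^!(R)$. Fix $k\ge 2$ prime to $p$. The construction is natural in the motivic spectrum, so $\psi^k$ acts on the filtered spectrum $G_R^\bullet$. We check the hypotheses of Lemma~\ref{lmm:weights} with $a=-c$ and $\lambda_j=k^j$.

Hypothesis (i) follows from Lemma~\ref{lmm:lisse}~(i), formula \eqref{eq:supports} and (M3). The constant $b$ depends only on $\dim P$. By (M4), $\psi^k$ acts as $k^j$ on the homotopy groups of both $Ls_j\KGL(R)_{(p)}$ and $(s_j\KGL)^!(R)_{(p)}$, which gives (ii). By \eqref{eq:supports}, periodicity and (M1) we have $(f_{-c}\KGL)^!(R)=\KGL^!(R)$. Hence $G_R^{-c}=0$ by Lemma~\ref{lmm:lisse}~(i) and (P3), which gives (iii).

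So the family $(\gr^nG_R)_R$ is negligible. Up to a shift it is the family of cones in the statement.
\end{proof}

\begin{thr}[Comparison on the model]\label{thr:cycle}
Let $\scrX$ be regular, flat and of finite type over $\Z_p$, and let $n\ge0$. There is an integer $e\ne0$ that kills the cohomology sheaves of the cone of $\gamma_r$ for all $r$. Consequently the $\gamma_r$ induce an equivalence
\[
R\Gamma_\syn(\scrX,\Q_p(n))\xrightarrow{\ \sim\ }R\Gamma_\et(\scrX,\Q_p(n))\ .
\]
\end{thr}
\begin{proof}
The first assertion can be checked on a finite open cover, so we may assume that we are in the situation of \ref{prg:supports}. By Prop.~\ref{prp:local} and Remark~\ref{rmk:isog} there is $e\neq 0$ that kills the cokernel of
\begin{equation}\label{eq:coker}
H^i(L\HZ(n)(R)/p^r)\to H^i(\HZ(n)^!(R)/p^r)
\end{equation}
for all $R$, all $r$ and $n\le i\le2n$. For $i>n$ the source is zero by Lemma~\ref{lmm:lisse}~(ii), and the target is $H^i(R,\Z/p^r(n))$ by (P1). So $e$ kills $\mathcal H^i(\Z/p^r(n))$.

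It remains to treat $\mathcal T_r/\mathcal S_r$. Let $\xi\in H^n_\et(U,\mu_{p^r}^{\ox n})$ be unramified. By (C3) we may view it in $H^n(\HZ(n)(U)/p^r)$. Fix $\eta$. The kernel of the tame symbol at $\eta$ on $K^M_n(F)/p^r$ is generated by the symbols of units of $R_\eta$. Such a symbol is the pull-back of the universal symbol along a map $\Spec R_\eta\to\mathbb G_{m,\Z_p}^n$. Therefore $\xi|_F$ extends to a class in $H^n(\HZ(n)(R_\eta)/p^r)$. Applying $\theta$, we see that $\theta(\xi)|_F$ extends to $H^n(\HZ(n)^!(R_\eta)/p^r)$.

This holds for every $\eta$. By (P1) and the last assertion of Lemma~\ref{lmm:low}, there is $\zeta\in H^n(\HZ(n)^!(R)/p^r)$ with $\zeta|_U=\theta(\xi)$. Choose $\lambda$ in the source of \eqref{eq:coker} with image $e\zeta$. Then $\theta(\lambda|_U)=\theta(e\xi)$, so $\lambda|_U=e\xi$ by (P2). By Lemma~\ref{lmm:lisse}~(ii), $e\xi$ is a sum of symbols of units of $R$. Hence $e$ kills $\mathcal T_r/\mathcal S_r$.

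The cone of $\gamma_r$ has at most $n+1$ non-zero cohomology sheaves. So its hypercohomology groups are killed by $e^{n+1}$, and the second assertion follows from Remark~\ref{rmk:isog}.
\end{proof}

\section{The special fiber}
In this section $Y$ is any scheme of finite type over $\F_p$. It need not be reduced.

\begin{prg}[$\eh$-cohomology]\label{prg:eh}
The $\eh$-topology is generated by \'etale covers and abstract blow-ups \cite{Ge06}. On smooth $\F_p$-schemes the motivic complex modulo $p^r$ is $W_r\Omega^n_{\log}[-n]$ \cite{GL00}. Accordingly we put
\[
R\Gamma_\eh(Y,\Q_p(n))=\big(\lim_rR\Gamma_\eh(Y,W_r\Omega^n_{\log})[-n]\big)[1/p]\ .
\]
Under resolution of singularities, which is the setting in which \cite{Ge06} works with these groups, this is Geisser's complex. Without that hypothesis it is what one gets from the derived pull-back of the motivic complex to the $\eh$-site \cite{EM}.

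Write $L_\cdh$ for cdh sheafification, and put $N(Y)=\fib(K(Y)\to KH(Y))$. We use the following results of Elmanto and Morrow \cite[\S\S3--4]{EM}.
\begin{enumerate}
\item[(E1)] The motivic filtrations on $K$ and $KH$ induce a natural descending filtration on $N(Y)$, indexed by $j\ge0$. Its $j$-th graded piece is
\[
\fib\big(\Z_p(j)^\syn(Y)\to L_\cdh\Z_p(j)^\syn(Y)\big)[2j]\ .
\]
Its $j$-th step is $(j-b)$-connective, for some $b$ depending only on $Y$.
\item[(E2)] One has $L_\cdh\Z_p(j)^\syn(Y)/p^r\simeq R\Gamma_\eh(Y,W_r\Omega^j_{\log})[-j]$, compatibly in $r$.
\item[(E3)] Pull-back by the absolute Frobenius acts on the presheaf $\Z_p(j)^\syn$ as multiplication by $p^j$. It therefore acts in the same way on the cdh sheafification.
\end{enumerate}
\end{prg}

\begin{prg}[Transfers]\label{prg:transfers}
Let $g:Y'\to Y$ be finite locally free of degree $\delta>0$. Push-forward of perfect complexes defines maps $g_*$ on $K$, $KH$, $N$ and on topological cyclic homology $\TC$. They commute with base change, and $g_*g^*$ is multiplication by $[g_*\mathcal O_{Y'}]\in K_0(Y)$. The class $[g_*\mathcal O_{Y'}]-\delta$ vanishes on the members of a finite open cover of $Y$, so it is nilpotent. Hence $[g_*\mathcal O_{Y'}]$ divides a power of $\delta$ in $K_0(Y)$.
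\end{prg}

\begin{prp}\label{prp:KH}
The spectrum $N(Y)$ is negligible.
\end{prp}
\begin{proof}
Let $Z\subset Z'$ be a nilpotent thickening of $\F_p$-schemes of finite type. Then $K(Z')\to K(Z)$ is an isogeny. For affine schemes this is \cite[Thm.~A]{GH}, and the general case follows by Mayer--Vietoris. As $KH$ is nil-invariant, $N(Z')\to N(Z)$ is an isogeny too.

Next let $\widetilde Y\to Y$ be proper and an isomorphism outside a closed subscheme $Z\subset Y$. Let $Z_s$ be defined by the $s$-th power of the ideal of $Z$, and let $\widetilde Z_s$ be its preimage. Let $B_s$ be the total fiber of $K$ applied to the square formed by $\widetilde Z_s$, $Z_s$, $\widetilde Y$ and $Y$. By the first paragraph, $\pi_mB_s\to\pi_mB_1$ has cokernel of finite exponent. By pro-cdh descent \cite[Thm.~A]{KST} this map is zero for $s$ large. So $B_1$ is negligible. Since $KH$ satisfies cdh descent \cite{Ci}, the functor $N$ sends every abstract blow-up square to a square with negligible total fiber.

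We now argue by induction on $d=\dim Y$. By the two preceding paragraphs and the induction hypothesis, we may assume that $Y$ is integral. For the same reason, the truth of the proposition for an integral scheme of dimension $d$ is unchanged under proper birational maps.

Choose an alteration $Y_1\to Y$ with $Y_1$ regular \cite{dJ}. Then $N(Y_1)=0$. By \cite{RG} there is a blow-up $Y_2\to Y$ such that the strict transform $g:Y_3\to Y_2$ of $Y_1$ is flat. Being proper and generically finite, $g$ is then finite locally free. As $Y_3\to Y_1$ is proper and birational, $N(Y_3)$ is negligible. By \ref{prg:transfers} the kernel of $g^*:\pi_mN(Y_2)\to\pi_mN(Y_3)$ is killed by a power of $\deg g$. Hence $N(Y_2)$ is negligible, and so is $N(Y)$.
\end{proof}

\begin{thr}[Comparison on the special fiber]\label{thr:eh}
For every $n\ge0$ the maps
\[
\Z/p^r(n)^\syn(Y)\to R\Gamma_\eh(Y,W_r\Omega^n_{\log})[-n]\qquad(r\ge1)
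\]
form an isogeny. Consequently $R\Gamma_\syn(Y,\Q_p(n))\to R\Gamma_\eh(Y,\Q_p(n))$ is an equivalence.
\end{thr}
\begin{proof}
Apply Lemma~\ref{lmm:weights} to the filtration (E1) on $N(Y)_{(p)}$. Take for $\psi$ the pull-back by the absolute Frobenius of $Y$, and put $\lambda_j=p^j$. The three hypotheses follow from (E1), (E3) and Prop.~\ref{prp:KH} respectively. Hence $\Z_p(n)^\syn(Y)\to L_\cdh\Z_p(n)^\syn(Y)$ is an isogeny. We conclude by (E2) and Remark~\ref{rmk:isog}, since $\Z_p(n)^\syn(Y)$ is $p$-complete.
\end{proof}

\begin{prp}[$h$-descent]\label{prp:h}
The presheaf $D=R\Gamma_\eh(-,\Q_p(n))$ on $\F_p$-schemes of finite type satisfies descent for $h$-hypercovers.
\end{prp}
\begin{proof}
Before inverting $p$, this presheaf is an $\eh$-sheaf with cohomology in degrees $\ge0$. Inverting $p$ commutes with finite limits and with totalizations of such complexes. So $D$ is an $\eh$-sheaf with cohomology in degrees $\ge0$.

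Let $g:Y'\to Y$ be finite locally free and surjective, with \v Cech nerve $Y_\bullet$. To check descent for $g$ we may assume that $Y$ is connected. Consider the complex
\begin{equation}\label{eq:cech}
0\to\pi_m\TC(Y)[1/p]\xrightarrow{\partial}\pi_m\TC(Y_0)[1/p]\xrightarrow{\partial}\pi_m\TC(Y_1)[1/p]\to\cdots\ .
\end{equation}
Let $\sigma$ be the transfer along the projection that forgets the first factor. By base change and the projection formula, $\sigma\partial+\partial\sigma$ is multiplication by $[g_*\mathcal O_{Y'}]$. This class acts invertibly by \ref{prg:transfers}, so \eqref{eq:cech} is exact.

For any $Z$ of finite type over $\F_p$, the spectrum $\TC(Z)$ has a natural filtration with graded pieces $\Z_p(j)^\syn(Z)[2j]$, $j\ge0$. The connectivity of its $j$-th step tends to infinity with $j$ (\cite{BMS}, \cite[\S5]{AMMN}). By (E3) the spectral sequence of this filtration degenerates after inverting $p$, and $H^{2n-m}_\syn(Z,\Q_p(n))$ is the $p^n$-eigenspace of Frobenius on $\pi_m\TC(Z)[1/p]$. This eigenspace is a natural direct summand. By Theorem~\ref{thr:eh}, the complex analogous to \eqref{eq:cech} for $H^iD$ is therefore exact for every $i$. As $D$ is uniformly bounded below, it satisfies descent for $g$.

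The fppf topology is generated by Zariski covers and finite locally free surjections \cite[Tag~05WM]{St}, so $D$ is an fppf sheaf. An fppf sheaf that sends abstract blow-up squares to cartesian squares is an $h$-sheaf \cite[Thm.~2.9]{BS}. Finally, a sheaf that is uniformly bounded below satisfies descent for hypercovers.
\end{proof}

\begin{crl}[Rigid cohomology]\label{crl:rigid}
Let $Y$ be proper over $\F_p$. Then
\[
R\Gamma_\eh(Y,\Q_p(n))\simeq\fib\big(\varphi-p^n:R\Gamma_\rig(Y/\Q_p)\to R\Gamma_\rig(Y/\Q_p)\big)\ .
\]
This is a perfect complex with no cohomology in degrees $<2n$. Its cohomology in degree $2n$ is $H^{2n}_\rig(Y/\Q_p)^{\varphi=p^n}$.
\end{crl}
\begin{proof}
By \cite{dJ} there is a proper hypercover $Y_\bullet\to Y$ whose terms are smooth and projective. By Theorem~\ref{thr:eh} and \cite[\S8]{BMS}, the complex $R\Gamma_\eh(Y_m,\Q_p(n))$ is naturally the fiber of $\varphi-p^n$ on $R\Gamma_\crys(Y_m/\Z_p)[1/p]$. The totalization of the latter complexes is $R\Gamma_\rig(Y/\Q_p)$, compatibly with Frobenius \cite{Ts,Na}. The formula follows from Prop.~\ref{prp:h}, and perfectness follows from the finiteness of rigid cohomology.

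The eigenvalues of $\varphi$ on $H^q_\crys(Y_m/\Z_p)[1/p]$ are Weil numbers of weight $q$ \cite{KM}. By the descent spectral sequence, those on $H^i_\rig(Y/\Q_p)$ have weight $\le i$. So $\varphi-p^n$ is bijective on $H^i_\rig(Y/\Q_p)$ for $i<2n$, which gives the remaining assertions.
\end{proof}

\section{The exact triangle}

\begin{prg}[The Beilinson fiber square]
Let $A$ be a $p$-complete, $p$-torsion free quasisyntomic ring. An example is the $p$-completion of a regular flat $\Z_p$-algebra of finite type. Let $L\Omega_A$ be its $p$-completed derived de Rham complex over $\Z_p$, with the Hodge filtration. By \cite[Thm.~6.17]{AMMN} there is for each $n\ge0$ a fiber sequence, functorial in $A$,
\begin{equation}\label{eq:beilinson}
(L\Omega_A/F^n)[1/p][-1]\to R\Gamma_\syn(A,\Q_p(n))\to R\Gamma_\syn(A/p,\Q_p(n))\ .
\end{equation}
\end{prg}

\begin{thr}[The Flach--Morin triangle]\label{thr:main}
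Let $\scrX$ be a regular scheme, proper over $\Z_p$, with generic fiber $X$ and special fiber $Y$. For every $n\ge0$ there is an exact triangle of perfect complexes of $\Q_p$-vector spaces
\[
R\Gamma_\dR(X/\Q_p)/F^n[-1]\longrightarrow R\Gamma_\et(\scrX,\Q_p(n))\longrightarrow R\Gamma_\eh(Y,\Q_p(n))\ .
\]
\end{thr}
\begin{proof}
We may assume that $\scrX$ is connected. If it is not flat over $\Z_p$, then $\scrX=Y$ is smooth over $\F_p$ and $X$ is empty. In this case both $\Z/p^r(n)$ and $\Z/p^r(n)^\syn$ are $W_r\Omega^n_{\log}[-n]$ on $Y_\et$ \cite{GL00,BMS}, and the statement follows from Theorem~\ref{thr:eh} and Cor.~\ref{crl:rigid}.

Assume now that $\scrX$ is flat, and let $\widehat\scrX$ be its $p$-adic completion. Choose a finite affine cover of $\widehat\scrX$, and take the limit of \eqref{eq:beilinson} over the intersections of its members. This limit is finite, so it commutes with inverting $p$. We get a fiber sequence
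\[
R\Gamma(\widehat\scrX,L\Omega/F^n)[1/p][-1]\to R\Gamma_\syn(\widehat\scrX,\Q_p(n))\to R\Gamma_\syn(Y,\Q_p(n))\ .
\]
We identify its three terms.

The complex $L\Omega_{\scrX/\Z_p}/F^n$ has a finite filtration with graded pieces $\bigwedge^qL_{\scrX/\Z_p}[-q]$, for $q<n$. These are perfect, because $\scrX$ is a local complete intersection over $\Z_p$. As $\scrX$ is proper, their derived global sections are perfect over $\Z_p$, hence unchanged by $p$-completion. So the first term is $R\Gamma(X,\Omega^{<n}_{X/\Q_p})[-1]=R\Gamma_\dR(X/\Q_p)/F^n[-1]$.

By its construction in \cite[\S8]{BL}, the syntomic cohomology of $\scrX$ is a fiber product. The factors are the syntomic cohomology of $\widehat\scrX$ and the \'etale cohomology of $X$, and the base is the \'etale cohomology of the rigid generic fiber of $\widehat\scrX$. The last two agree because $\scrX$ is proper. So the second term is $R\Gamma_\syn(\scrX,\Q_p(n))$, which is $R\Gamma_\et(\scrX,\Q_p(n))$ by Theorem~\ref{thr:cycle}.

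The third term is $R\Gamma_\eh(Y,\Q_p(n))$ by Theorem~\ref{thr:eh}, and it is perfect by Cor.~\ref{crl:rigid}. The first term is perfect as well, hence so is the second.
\end{proof}

\begin{rmk}
Flach and Morin start from a regular scheme proper over $\Z$. Its base change to $\Z_p$ is regular, so the theorem applies to it. They also allow $n<0$. In that case $\Z/p^r(n)$ is by definition the extension by zero of $\mu_{p^r}^{\ox n}$ from the locus where $p$ is invertible. The outer terms of the triangle are then zero, and the middle one is zero by proper base change. Thus ${\bf D}_p(\scrX,n)$ holds for all primes $p$ and all $n\in\Z$.
\end{rmk}

\begin{crl}\label{crl:explicit}
With the above notation the groups $H^i_\et(\scrX,\Q_p(n))$ have finite dimension, and
\[
H^{i-1}_\dR(X/\Q_p)/F^n\xrightarrow{\ \sim\ }H^i_\et(\scrX,\Q_p(n))\qquad\text{for }i<2n\ .
\]
In degree $2n$ there is an exact sequence
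\[
0\to H^{2n-1}_\dR(X/\Q_p)/F^n\to H^{2n}_\et(\scrX,\Q_p(n))\to H^{2n}_\rig(Y/\Q_p)^{\varphi=p^n}\to H^{2n}_\dR(X/\Q_p)/F^n\ .
\]
\end{crl}
\begin{proof}
The Hodge spectral sequence of $X$ degenerates, so $H^i(R\Gamma_\dR(X/\Q_p)/F^n)=H^i_\dR(X/\Q_p)/F^n$. Now take the long exact sequence of Theorem~\ref{thr:main} and apply Cor.~\ref{crl:rigid}.
\end{proof}

\begin{rmk}
Like the conjecture, Theorem~\ref{thr:main} is a statement with $\Q_p$-coefficients. We bound the torsion in Theorems~\ref{thr:cycle} and~\ref{thr:eh}, but we do not show that it is finite. So we do not prove that the underlying complexes of $\Z_p$-modules are perfect, which is a separate ingredient of the correction factor in \cite{FM}. Nor do we compare the first map of the triangle with the Bloch--Kato exponential.
\end{rmk}

\end{document}
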